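\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}

\title{Linear upper bounds for Thue--Mahler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Thue--Mahler equation with $n\ge3$ distinct roots, over any number field and with $s$ places, has at most $Cns^2(\log 2s)^3+\exp(Cs(\log n)^2/n)$ solutions. For each fixed $s$ this is linear in $n$, which is the correct order of growth. The previous bound, due to Evertse (1997), was $(5\cdot10^6n)^s$.
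\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be an irreducible binary form of degree $n\ge3$ with integer coefficients. Thue showed that $F(a,b)=m$ has finitely many integer solutions, and Mahler~\cite{Mah33} showed that there are only finitely many coprime pairs $(a,b)$ for which $F(a,b)$ is composed of a given finite set of primes. Counting these solutions is a classical problem. Evertse~\cite{Ev84} found the first bounds that do not depend on the coefficients of $F$, confirming a conjecture of Siegel. Bombieri and Schmidt~\cite{BS87} then proved that $F(a,b)=\pm1$ has $O(n)$ solutions, which is optimal. The survey~\cite{EGS} describes the history.

We work in the usual general setting. Let $K$ be a number field, let $S$ be a set of $s$ places of $K$ that includes the archimedean ones, and let $\cO_S$ be the ring of $S$-integers. Let $F\in\cO_S[X,Y]$ be a binary form with exactly $n\ge3$ distinct roots in $\PP(\overline K)$. A \emph{solution} of the Thue--Mahler equation is a point $(a:b)\in\PP(K)$ with
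\[
a,b\in\cO_S,\qquad F(a,b)\in\cO_S^\times .
\]
Write $N(n,s)$ for the largest possible number of solutions, over all such $K$, $S$, and $F$. The form $\prod_{i=1}^n(X-iY)-Y^n$ is well known to be irreducible over $\QQ$, and it has the solutions $(1:0)$ and $(i:1)$ for $1\le i\le n$. Hence $N(n,s)\ge n+1$.

\medskip

For irreducible $F$, Bombieri~\cite{Bom94} bounded the number of solutions by $(12n)^{12s}$ when $n\ge6$, and Evertse~\cite{Ev97} lowered this to
\[
(5\cdot10^6\,n)^s .
\]
To our knowledge this has remained the best general bound. It leaves open the order of growth in $n$ for every $s\ge2$: the exponent could be anywhere between $1$ and $s$. The same gap appears for Thue's equation $F(a,b)=m$ in coprime integers, where the Bombieri--Schmidt bound is $O(n^{1+\omega(m)})$ and $\omega(m)$ counts the prime factors of $m$. Section~\ref{sec:review} discusses other bounds.

Our main result closes this gap. The growth in $n$ is linear for every $s$, and the base of the exponential in $s$ tends to $1$ as $n$ grows.

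\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $n\ge3$ and $s\ge1$,
\[
N(n,s)\le Cns^2(\log2s)^3+\exp\left(\frac{Cs(\log n)^2}{n}\right).
\]
If $n\ge s^{20}$, then $N(n,s)\le Csn$. In particular, $N(n,s)=\Theta(n)$ for every fixed $s$.
\end{theorem}

The proof adapts the method by which Sah, Sawhney, Stoner, and Zhao~\cite{SSSZ} bounded the packing density of superballs. They twist an $\ell_p$-code, one coordinate at a time, into a Euclidean code, and then gain from the Kabatiansky--Levenshtein bound~\cite{KL78} at angles just below $\pi/2$. The product formula makes the solutions of a Thue--Mahler equation into a kind of $\ell_1$-code whose coordinates are the places in $S$. We twist it, one place at a time, into a Euclidean code with angles at least $\pi/2-O(1/n)$ and effective dimension $O(sn\log n)$. The code bound then gives the expression in Theorem~\ref{thm:main}.

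\begin{remark}
Several other ideas are borrowed. Angle bounds for Diophantine solutions go back to Mumford~\cite{Mum65}, and Helfgott and Venkatesh~\cite{HV06} combined them with the Kabatiansky--Levenshtein bound on elliptic curves. The kernel in \eqref{eq:product} below is a discrete Arakelov--Green function (see~\cite{BR10}). Positive definite kernels built from nested residue classes also appear in the recent solution of Erd\H os problem 126, reported in~\cite{AB26}. For large solutions we follow the classical route of Mahler~\cite{Mah33} and Bombieri and Schmidt~\cite{BS87}.
\end{remark}

\section{Proof of main theorem}\label{sec:proof}

The letters $c$ and $C$ denote positive absolute constants that may change from line to line, and the constants in $O(\cdot)$ and $\ll$ are absolute. Until the last proof in this section, we assume that $n$ exceeds a sufficiently large absolute constant.

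\subsection{A spherical code bound}
The Kabatiansky--Levenshtein bound shows that spherical codes with inner products at most a small $\varepsilon$ have exponential rate $O(\varepsilon^2\log(1/\varepsilon))$. We need a version for vectors that only have a large component in a low-dimensional subspace. Its proof combines Welch's inequality~\cite{Wel74} with a cubic polynomial of the kind used by Levenshtein~\cite{Lev79}.

\begin{lemma}\label{lem:code}
Let $\varepsilon,p>0$. Let $u_1,\dots,u_N$ be vectors of norm at most $1$ in a real Hilbert space, with $\ip{u_i}{u_j}\le\varepsilon$ for $i\ne j$. Suppose that their projections to some subspace $E$ of dimension at most $R$ all have squared norm at least $p$. Let $k\ge1$ be odd and put $\mu=p^{2k}/\binom{R+k-1}{k}$. If $\mu\ge4\varepsilon^{2k}$, then
\[
N\le\frac8\mu+\frac{16\varepsilon^k}{\mu^2}.
\]
\end{lemma}

\begin{proof}
Choose $i$ and $j$ independently and uniformly, and put $t=\ip{u_i}{u_j}^k$ and $\delta=\varepsilon^k$. Each moment $m_r=\mathbb Et^r=\norm{\mathbb E\,u_i^{\otimes kr}}^2$ is nonnegative. Moreover, $m_2$ is the squared Hilbert--Schmidt norm of the operator $\mathbb E\,u_i^{\otimes k}(u_i^{\otimes k})^{\mathsf T}$, whose compression to $\operatorname{Sym}^kE$ has trace at least $p^k$. So $m_2\ge\mu$ by Cauchy--Schwarz.

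Let $a=\min\{1,\mu/(2\delta)\}$. Since $4\delta^2\le\mu\le1$, we have $a\ge2\delta$. The quantity $(t-\delta)(t+a)^2$ is nonpositive if $i\ne j$ and at most $4$ if $i=j$. Hence
\[
\frac4N\ge m_3+(2a-\delta)m_2+a(a-2\delta)m_1-\delta a^2\ge a\mu-\delta a^2\ge\frac{a\mu}2.\qedhere
\]
\end{proof}

\subsection{Local distances}
For each place $v$ of $K$, let $|\cdot|_v$ be the corresponding absolute value that restricts to a standard one on $\QQ$. Fix an extension to $\overline K$, with completion $\CC_v$. Put $w_v=[K_v:\QQ_v]/[K:\QQ]$, and let $\iota_v$ be $1$ if $v$ is archimedean and $0$ otherwise. Thus $\sum_vw_v\iota_v=1$, and $\sum_vw_v\log|a|_v=0$ for $a\in K^\times$. For $x,y\in\PP(\CC_v)$ define
\[
\lambda_v(x,y):=-\log\frac{|\det(x,y)|_v}{\norm x_v\norm y_v}\in[0,\infty],
\]
with the Euclidean norm if $v$ is archimedean and the maximum norm otherwise. The triangle inequality for the chordal metric gives
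\begin{equation}\label{eq:triangle}
\min\{\lambda_v(x,y),\lambda_v(y,z)\}\le\lambda_v(x,z)+\iota_v\log2 .
\end{equation}
Write $U_v(x,t):=\{y:\lambda_v(x,y)\ge t\}$.

We introduce a family $\cD_v$ of balls and a measure $\nu_v$ on it. If $v$ is nonarchimedean, $\cD_v$ consists of the balls $U_v(x,t)$ with $t>0$, each labelled by $t$. The measure is Lebesgue measure in $t$ times counting measure on the distinct balls with label $t$.

If $v$ is archimedean, identify $\PP(\CC)$ with the unit sphere, so that $\lambda_v(x,y)=-\log\sin(\phi/2)$ for points at angle $\phi$. Then $\cD_v$ consists of the closed caps with center $e$ and angular radius $\theta\in(0,\pi/2)$, and $d\nu_v=4\,de\,d\theta/\sin^3\theta$, where $de$ is the uniform probability measure.

\begin{lemma}\label{lem:balls}
Let $x,y\in\PP(\CC_v)$ be distinct, let $A$ be a finite nonempty set not containing $x$, and let $t>0$. Then
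\begin{enumerate}
\item[(a)] $\nu_v\{D:x,y\in D\}=\lambda_v(x,y)$;
\item[(b)] $\nu_v\{D:x\in D,\ D\cap A\ne\emptyset\}\le\max_{\alpha\in A}\lambda_v(x,\alpha)+C\iota_v$;
\item[(c)] $t-C\iota_v\le\nu_v\{D:D\supseteq U_v(x,t)\}<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Finiteness in (c) follows from (a). If $v$ is nonarchimedean, the only ball with label $t$ that contains $x$ is $U_v(x,t)$, and the remaining claims are immediate.

Let $v$ be archimedean, and view the open unit ball as the Klein model of hyperbolic space, with distance $d$. Caps correspond to half-spaces missing the origin, and $\nu_v$ is the invariant measure on their boundary planes. By Crofton's formula (see~\cite{Rob98}), the planes separating two points have measure proportional to the distance between the points. The constant is $1$, because the planes separating $0$ from $rx$ have measure asymptotic to $4r\int\max\{e\cdot x,0\}\,de=r$ as $r\to0$. The half-spaces that contain $rx$ and $ry$ but not $0$ therefore have measure
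\[
\tfrac12\bigl(d(0,rx)+d(0,ry)-d(rx,ry)\bigr).
\]
Here $\tanh d(0,rx)=r$ and $\cosh d(rx,ry)=(1-r^2\cos\phi)/(1-r^2)$. Letting $r\to1$ gives $-\log\sin(\phi/2)$, which proves (a).

The radii of the caps containing $x$ have density $2(1-\cos\theta)/\sin^3\theta=1/\theta+O(1)$. A cap containing $x$ and $\alpha$ has radius at least $\exp(-\lambda_v(x,\alpha))$, and (b) follows. For (c) we may assume $t\ge1$. Then $U_v(x,t)$ is a cap of radius $\phi\le\pi\exp(-t)<\pi/2$, and the measure in question is
\[
\int_\phi^{\pi/2}\frac{2(1-\cos(\theta-\phi))}{\sin^3\theta}\,d\theta
\ge\int_\phi^{\pi/2}\frac{2(1-\cos\theta-\phi\sin\theta)}{\sin^3\theta}\,d\theta\ge\log\frac1\phi-C.\qedhere
\]
\end{proof}

Let $B\subset\PP(\overline K)$ be the set of roots of $F$.

\begin{lemma}\label{lem:balance}
For each $v$, after a change of coordinates in $\mathrm{PGL}_2(\CC_v)$, every $D\in\cD_v$ contains at most $3n/4$ roots. If $v$ is archimedean, we may also arrange that every closed hemisphere contains at least $n/4$ roots.
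\end{lemma}

\begin{proof}
Let $v$ be nonarchimedean. In an affine coordinate with no root at infinity, take a closed disc of least radius that contains more than $n/2$ roots. Its radius is the distance between two roots, so an affine map takes it to the unit disc. By minimality, every residue class now contains at most $n/2$ roots. Each $D\in\cD_v$ lies in one residue class.

Let $v$ be archimedean. The centerpoint theorem~\cite{Rado46} gives a point $o\in\mathbb R^3$ such that every closed half-space containing $o$ contains at least $n/4$ roots. As $n>4$, the point $o$ lies in the open unit ball. Move it to the origin by a hyperbolic isometry in $\mathrm{PGL}_2(\CC)$. This gives the claim about hemispheres, and each $D\in\cD_v$ is disjoint from a closed hemisphere.
\end{proof}

From now on, $\lambda_v$ and $\cD_v$ refer to these coordinates if $v\in S$ and to the original coordinates if $v\notin S$.

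\subsection{The twist}
Let $\Omega$ be the disjoint union, over $v\in S$, of the sets $\{D\in\cD_v:D\cap B\ne\emptyset\}$, with the measure $\nu=\sum_{v\in S}w_v\nu_v$. For $D\in\Omega$ put $\beta(D)=|D\cap B|/n$ and $\gamma(D)=\beta(D)-1/n$. For a solution $x$, let $\chi_x(D)$ be $1$ if $x\in D$ and $0$ otherwise. The \emph{twist} of $x$ is
\[
x^*:=\chi_x-\gamma\in L^2(\Omega,\nu).
\]
Both $\chi_x$ and $\gamma$ have supports of finite measure, by Lemma~\ref{lem:balls}(a).

\begin{remark}
For $p=1$, the twist of \cite{SSSZ} would send a coordinate $t\ge0$ to $\sqrt t$. Here a local proximity $t$ becomes an indicator function of norm about $\sqrt t$. The advantage is that two proximities $t,t'$ to the same root have inner product about $\min\{t,t'\}$, which the product formula controls, instead of $\sqrt{tt'}$.
\end{remark}

We measure the size of a solution in two ways:
\[
\tau(x):=\norm{\chi_x}^2,\qquad
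\eta(x):=\int\chi_x\beta\,d\nu=\frac1n\sum_{v\in S}w_v\sum_{\alpha\in B}\lambda_v(x,\alpha).
\]
At an archimedean place, at least $n/4$ roots lie within angle $\pi/2$ of $x$. Together with $1/n\le\beta\le1$, this gives
\begin{equation}\label{eq:sizes}
\tfrac18\log2\le\eta(x)\le\tau(x)\le n\eta(x).
\end{equation}
Let $I_v$ be the average of $\lambda_v(\alpha,\alpha')$ over pairs of distinct roots, and put $I=\sum_vw_vI_v$. Unrestricted sums over $v$ run over all places of $K$.

\begin{lemma}\label{lem:twist}
We have $\norm\gamma^2\le I$. Any two distinct solutions $x,y$ satisfy
\begin{equation}\label{eq:product}
\sum_vw_v\lambda_v(x,y)+I=\eta(x)+\eta(y)
\end{equation}
and
\begin{equation}\label{eq:angle}
\ip{x^*}{y^*}\le\frac{\tau(x)+\tau(y)}n .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:balls}(a),
\[
I\ge\sum_{v\in S}w_vI_v=\int\beta\,\frac{n\beta-1}{n-1}\,d\nu\ge\norm\gamma^2 .
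\]

Let $v\notin S$. By Gauss's lemma, $F$ is a $v$-integral constant times a product of forms $\det(\cdot,\alpha)$ with $\norm\alpha_v=1$. A solution has coordinates with $\norm x_v\le1$ and $|F(x)|_v=1$. Hence
\begin{equation}\label{eq:integral}
\lambda_v(x,\alpha)=0\qquad(v\notin S,\ \alpha\in B).
\end{equation}
Now consider the product of cross-ratios
\[
\Pi=\prod_{\alpha\ne\alpha'\in B}\frac{\det(x,y)\det(\alpha,\alpha')}{\det(x,\alpha)\det(y,\alpha')}.
\]
It is nonzero and Galois invariant, so it lies in $K^\times$. Cross-ratios do not depend on coordinates, so for every $v$,
\[
-\frac{\log|\Pi|_v}{n(n-1)}=\lambda_v(x,y)+I_v-\frac1n\sum_{\alpha\in B}\bigl(\lambda_v(x,\alpha)+\lambda_v(y,\alpha)\bigr).
\]
The product formula and \eqref{eq:integral} give \eqref{eq:product}.

Finally, $\ip{\chi_x}{\chi_y}\le\sum_vw_v\lambda_v(x,y)$ by Lemma~\ref{lem:balls}(a), and $\ip{\chi_x}\gamma=\eta(x)-\tau(x)/n$. Expanding $\ip{x^*}{y^*}$ and using \eqref{eq:product} and $\norm\gamma^2\le I$ gives \eqref{eq:angle}.
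\end{proof}

Next we find the subspaces required by Lemma~\ref{lem:code}.

\begin{lemma}\label{lem:dimension}
Let $\ell>0$, and for each $v\in S$ let $B_v\subseteq B$ be nonempty with $|B_v|\le m$. There are at most $\binom{s+\lfloor s/n\rfloor}{s}$ subspaces of $L^2(\Omega,\nu)$, each of dimension $O(sm\log n)$, with the following property. If a solution $x$ satisfies
\[
\sum_{v\in S}w_v\,\nu_v\{D:x\in D,\ D\cap B_v\ne\emptyset\}\ge\ell,
\]
then the projection of $x^*$ to one of these subspaces has squared norm at least $c\ell$.
\end{lemma}

\begin{proof}
Let $f$ be the indicator of a set of balls in $\Omega$ that all contain $x$. Since $\gamma\le3/4$, we have $\ip f{x^*}\ge\norm f^2/4$. So the projection of $x^*$ to any subspace containing $f$ has squared norm at least $\norm f^2/16$. It suffices to find such an $f$ with $\norm f^2\gg\ell$ in one of our subspaces. Let $C_1$ be a large absolute constant.

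Suppose first that $\ell\le C_1$. Cover the sphere by $O(1)$ caps $U$ of radius $\pi/20$. For each archimedean $v$ and each $U$, take the indicator of $\{D\in\cD_v\cap\Omega:D\supseteq U\}$, and use the span of these $O(s)$ functions. If $x\in U$, then some root lies within angle $\pi/2$ of $x$, and this root and $U$ lie in a common cap of radius $7\pi/20$. So the corresponding set has $\nu_v$-measure at least $c$. Adding one such indicator for each archimedean $v$ gives $\norm f^2\ge c\gg\ell$.

Suppose now that $\ell>C_1$. By Lemma~\ref{lem:balls}(b), there are $\alpha_v\in B_v$ and real numbers $0\le a_v\le w_v\lambda_v(x,\alpha_v)$ with $\sum_{v\in S}a_v=\ell/2$. Put $q=\ell/(4s)$ and $k_v=\lfloor a_v/(2nq)\rfloor$. Then $\sum k_v\le s/n$, so the vector $(k_v)$ has at most $\binom{s+\lfloor s/n\rfloor}s$ possible values. Given this vector, put
\[
L_v=\{0,\,2nqk_v\}\cup\{2^jq:j\in\mathbb Z,\ 1\le2^j\le2n\}.
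\]
Its subspace is spanned by the indicators of the sets
\[
\{D\in\cD_v:D\supseteq U_v(\alpha,l/w_v)\},\qquad v\in S,\quad\alpha\in B_v,\quad l\in L_v\setminus\{0\},
\]
and has dimension $O(sm\log n)$. Let $l_v$ be the largest element of $L_v$ not exceeding $a_v$, so that $l_v\ge(a_v-q)/2$. Let $f$ be the sum of the indicators indexed by $(v,\alpha_v,l_v)$ with $l_v>0$. All the balls involved contain $x$, and Lemma~\ref{lem:balls}(c) gives
\[
\norm f^2\ge\sum_{v\in S}l_v-C\ge\ell/8-C\ge\ell/16.\qedhere
\]
\end{proof}

Fix any finite set of at least three solutions. Remove three solutions $y_1,y_2,y_3$ with the smallest values of $\tau$, call the remaining set $\cX$, and put $\tau_0=\max_i\tau(y_i)$. Our task is to bound $|\cX|$. By \eqref{eq:sizes} and \eqref{eq:product},
\begin{equation}\label{eq:base}
\tau_0\gg1,\qquad I\le2\tau_0,\qquad\sum_vw_v\lambda_v(y_i,y_j)\le2\tau_0\quad(i\ne j).
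\end{equation}
Hence $\norm{x^*}^2\le\tau(x)+\norm\gamma^2\le3\tau(x)$ for $x\in\cX$. Put $\cX(T)=\{x\in\cX:T\le\tau(x)<2T\}$. By \eqref{eq:angle}, the vectors $x^*/\sqrt{6T}$ with $x\in\cX(T)$ have norm at most $1$ and pairwise inner products at most $1/n$.

The next two counts have the same shape, which we abbreviate as
\[
\Phi:=\begin{cases}Cns^2(\log n)^2&\text{if }s\log n\le c_0n,\\ \exp(Cs(\log n)^2/n)&\text{otherwise.}\end{cases}
\]
Here $c_0$ is a small absolute constant, fixed in the next proof. In the second case $\log(ns)\ll s(\log n)^2/n$, so any factor $(ns)^{O(1)}$ can be absorbed into $\Phi$.

\begin{lemma}\label{lem:scale}
For every $T>0$ we have $|\cX(T)|\le\Phi$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:dimension} with $B_v=B$ and $\ell=T$. This gives one subspace if $s<n$, and $\exp(O(s\log n/n))$ subspaces in general. To the solutions served by each subspace, apply Lemma~\ref{lem:code} with $\varepsilon=1/n$, $p=c$, and $R=\lceil Csn\log n\rceil$. Take $k$ to be the least odd integer with $k\ge s\log n/(c_0n)$. Then $k\le R$, and if $c_0$ is small enough,
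\[
\mu\ge\left(\frac{p^2k}{2eR}\right)^k\ge\left(\frac4{n^2}\right)^k\ge4\varepsilon^{2k}.
\]
If $s\log n\le c_0n$, then $k=1$ and the resulting bound is $O(R+R^2/n)=O(ns^2(\log n)^2)$. Otherwise $k\ll s\log n/n$, and the bound for each subspace is at most $24n^{3k}$.
\end{proof}

\subsection{Large solutions}
Call $x\in\cX$ \emph{large} if $\eta(x)\ge n^{20}\tau_0$. By \eqref{eq:sizes}, the other elements of $\cX$ satisfy $\tau_0\le\tau(x)\le n^{21}\tau_0$, so they lie in $O(\log n)$ of the sets $\cX(T)$.

Large solutions are very good approximations to the roots in the $K$-rational coordinate
\[
z(x):=\frac{\det(x,y_1)\det(y_3,y_2)}{\det(x,y_2)\det(y_3,y_1)}.
\]
Write $h$ for the absolute logarithmic Weil height, and put $\rho_v(x,\alpha)=\log^+(1/|z(x)-z(\alpha)|_v)$.

\begin{lemma}\label{lem:heights}
Every root $\alpha$ has $h(z(\alpha))\le3n\tau_0$. If $x$ is large and $\alpha_v\in B$ maximizes $\lambda_v(x,\cdot)$, then
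\begin{gather}
\eta(x)/2\le h(z(x))\le2\eta(x),\label{eq:height}\\
\sum_{v\in S}w_v\lambda_v(x,\alpha_v)\ge(n-1)\eta(x),\label{eq:close}\\
\sum_{v\in S}w_v\max\{\lambda_v(x,\alpha_v)-\rho_v(x,\alpha_v),0\}\le2\eta(x).\label{eq:loss}
\end{gather}
\end{lemma}

\begin{proof}
For any point $u\ne y_1,y_2$,
\[
\log|z(u)|_v=\lambda_v(u,y_2)-\lambda_v(u,y_1)+\lambda_v(y_1,y_3)-\lambda_v(y_2,y_3).
\]
With \eqref{eq:triangle}, this gives
\[
-\lambda_v(y_1,y_2)-\lambda_v(y_2,y_3)-\iota_v\log2\le\log^+|z(u)|_v-\lambda_v(u,y_2)\le\lambda_v(y_1,y_3).
\]
Taking $u=x$ and using \eqref{eq:product} and \eqref{eq:base}, we get $h(z(x))=\eta(x)+O(\tau_0)$, which implies \eqref{eq:height}. Since $B$ is Galois stable, taking $u=\alpha$ and using \eqref{eq:integral} gives
\[
\sum_{\alpha\in B}h(z(\alpha))=\sum_vw_v\sum_{\alpha\in B}\log^+|z(\alpha)|_v\le n\eta(y_2)+2n\tau_0\le3n\tau_0.
\]

For $\alpha\ne\alpha_v$, inequality \eqref{eq:triangle} gives $\lambda_v(x,\alpha)\le\lambda_v(\alpha,\alpha_v)+\iota_v\log2$. Hence
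\[
n\eta(x)\le\sum_{v\in S}w_v\lambda_v(x,\alpha_v)+n^2I+n\log2,
\]
and \eqref{eq:close} follows. Lastly,
\[
z(x)-z(\alpha)=\pm\frac{\det(x,\alpha)\det(y_1,y_2)\det(y_3,y_2)}{\det(x,y_2)\det(\alpha,y_2)\det(y_3,y_1)},
\]
so $\lambda_v(x,\alpha)-\rho_v(x,\alpha)\le\lambda_v(x,y_2)+\lambda_v(\alpha,y_2)+\lambda_v(y_1,y_3)$. The left side of \eqref{eq:loss} is therefore at most $\eta(x)+(n+3)\tau_0\le2\eta(x)$.
\end{proof}

We use the following quantitative form of Roth's theorem. It follows from Evertse and Ferretti \cite[Theorem 3.1]{EF13} in dimension two, with $\varepsilon=1$ and the linear forms $X_1-\zeta_vX_2$ and $X_2$.

\begin{theorem}[Evertse--Ferretti]\label{thm:EF}
Let $Z\subset\overline K$ be a $\mathrm{Gal}(\overline K/K)$-stable set of $n$ numbers of height at most $h_0$. Let $S'$ be a finite set of places, and for $v\in S'$ let $\zeta_v\in Z$ and $e_v\ge0$, with $\sum e_v=3$. Then $O((\log n)^2)$ elements $\xi\in K$ satisfy $h(\xi)\ge6n^2(h_0+1)$ and
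\[
w_v\log|\xi-\zeta_v|_v\le-e_vh(\xi)\qquad\text{for all }v\in S'.
\]
\end{theorem}

\begin{lemma}\label{lem:large}
There are at most $\Phi$ large solutions.
\end{lemma}

\begin{proof}
For a large $x$, put $b_v=w_v\rho_v(x,\alpha_v)/h(z(x))$. Lemma~\ref{lem:heights} gives $\sum_{v\in S}b_v\ge(n-3)/2\ge n/4$. Let $k=\lceil24s/n\rceil$. Then
\[
\sum_{v\in S}\lfloor kb_v/3\rfloor\ge kn/12-s\ge k,
\]
so there are integers $0\le k_v\le kb_v/3$ with sum $k$. Attach to $x$ the multiset that contains $(v,\alpha_v)$ with multiplicity $k_v$. There are at most $\binom{sn+k-1}k$ such multisets. This number is $sn$ if $s\le n/24$, and $\exp(O(s\log n/n))$ otherwise. Each multiset is attached to $O((\log n)^2)$ solutions, by Theorem~\ref{thm:EF} with $Z=z(B)$, $h_0=3n\tau_0$, $S'=\{v:k_v>0\}$, and $e_v=3k_v/k$.
\end{proof}

\subsection{Removing the logarithms}
So far we have $|\cX|\ll\Phi\log n$, which for fixed $s$ exceeds a linear bound by a factor $(\log n)^3$. To remove this factor we need a version of the Thue--Siegel principle with no dependence on $K$. We derive it in the standard way from two known results. Below, $h(P)$ is the projective height of a vector $P$, or of the coefficient vector of a polynomial $P$.

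The first is the absolute Siegel lemma of Roy and Thunder~\cite{RT96}. It implies that a nonzero subspace $V\subseteq\overline\QQ^{\,r}$ contains a nonzero vector $P$ with $h(P)\le h(V)/\dim V+\dim V$. Here $h(V)$ is Schmidt's logarithmic height, which is at most the sum of the Euclidean heights of any linear forms that define $V$.

The second is Roth's lemma in two variables \cite[Lemma 6.3.7]{BG06}. Let $P\in\overline\QQ[X,Y]$ be nonzero, with partial degrees at most $d_1$ and $d_2$. Its \emph{index} at a point is the least value of $i/d_1+j/d_2$ for which $\partial_X^i\partial_Y^jP$ is nonzero there. If $d_2/d_1\le\sigma\le1/2$ and $\min_id_ih(\xi_i)\ge\sigma^{-1}(h(P)+8d_1)$, then the index at $(\xi_1,\xi_2)$ is at most $4\sqrt\sigma$.

\begin{lemma}\label{lem:TS}
Let $Z$ and $h_0$ be as in Theorem~\ref{thm:EF}, let $\zeta\in Z$, and let $v$ be a place. Suppose that $\xi_1,\xi_2\in K$ satisfy $h(\xi_1)\ge n^{10}(h_0+1)$ and
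\[
w_v\log|\xi_i-\zeta|_v\le-n^{2/3}h(\xi_i)\qquad(i=1,2).
\]
Then $h(\xi_2)\le n^{10}h(\xi_1)$.
\end{lemma}

\begin{proof}
Suppose not. Write $h_i=h(\xi_i)$, and put $M=nh_2$, $d_1=\lceil M/h_1\rceil$, $d_2=n$, and $t=1/(4\sqrt n)$. Then $M=d_2h_2\le d_1h_1\le2M$, and
\begin{equation}\label{eq:negligible}
d_1(h_0+1)\le2M/n^{10}.
\end{equation}

We seek $P$ with partial degrees at most $d_1,d_2$ and index at least $t$ at $(\zeta',\zeta')$ for every $\zeta'\in Z$. This imposes at most $n(td_1+1)(td_2+1)\le d_1d_2/4$ linear conditions on $(d_1+1)(d_2+1)$ coefficients, and each condition has height $O(d_1(h_0+1))$. Siegel's lemma gives such a $P\ne0$ with $h(P)\ll nd_1(h_0+1)$. By \eqref{eq:negligible}, Roth's lemma applies with $\sigma=n^{-2}$, so $P$ has index at most $4/n\le t/2$ at $(\xi_1,\xi_2)$. Hence some divided derivative $Q=\partial_X^i\partial_Y^jP/(i!\,j!)$ has $Q(\xi_1,\xi_2)\ne0$ and index at least $t/2$ at every $(\zeta',\zeta')$.

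Let $L/K$ be a finite extension containing the coefficients of $P$. For a place $u$ of $L$, let $\norm P_u$ be the largest absolute value of a coefficient. Then
\[
\log|Q(\xi_1,\xi_2)|_u\le\log\norm P_u+d_1\log^+|\xi_1|_u+d_2\log^+|\xi_2|_u+Cd_1\iota_u .
\]
If $u$ lies over $v$, then $|\cdot|_u=|g(\cdot)|_v$ for some $g\in\mathrm{Gal}(\overline K/K)$. Since $Z$ is Galois stable, $gQ$ has index at least $t/2$ at $(\zeta,\zeta)$. Every monomial $(X-\zeta)^i(Y-\zeta)^j$ in its Taylor expansion therefore has $ih_1+jh_2\ge tM/2$. For these $u$ we get
\[
\log|Q(\xi_1,\xi_2)|_u\le\log\norm P_u+2d_1\log^+|\zeta|_v+Cd_1\iota_u-\frac{n^{2/3}tM}{2w_v}.
\]
The places over $v$ have total weight $w_v$, and $w_v\log^+|\zeta|_v\le nh_0$. The product formula in $L$ and \eqref{eq:negligible} now give
\[
\frac{n^{1/6}M}8\le h(P)+3M+O(nd_1(h_0+1))\le4M,
\]
which is false for large $n$.
\end{proof}

\begin{lemma}\label{lem:linear}
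If $n\ge s^{20}$, then $|\cX|\ll sn$.
\end{lemma}

\begin{proof}
Put $\kappa=n^{-1/10}$. Call $x\in\cX$ \emph{heavy} if $\eta(x)\ge\kappa\tau(x)$, and \emph{light} otherwise. Large solutions are light, because $\tau(x)$ is at least the left side of \eqref{eq:close}.

We first count the heavy solutions. For each $v\in S$, the sets $D\cap B$ with $D\in\cD_v$ take $O(n^3)$ values, since they are either cut out by half-spaces of $\mathbb R^3$ or pairwise nested or disjoint. By random sampling and a union bound, there is a set $B_v\subseteq B$ of size $O(\kappa^{-1}\log n)$ that meets every $D\in\cD_v$ containing at least $\kappa n/2$ roots.

Let $x\in\cX(T)$ be heavy. Balls with $\beta<\kappa/2$ contribute at most $\kappa\tau(x)/2$ to $\eta(x)=\int\chi_x\beta\,d\nu$. So the other balls containing $x$ have measure at least $\kappa T/2$. Lemma~\ref{lem:dimension} applies with $\ell=\kappa T/2$ and gives a single subspace, since $s<n$. Now use Lemma~\ref{lem:code} with
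\[
k=1,\qquad\varepsilon=1/n,\qquad p=c\kappa,\qquad R\ll s\kappa^{-1}(\log n)^2 .
\]
Here $\mu=p^2/R\gg n^{-7/20}(\log n)^{-2}$, so $\mu\ge n^{-1/2}$, and $\cX(T)$ contains $O(\sqrt n)$ heavy solutions. There are thus $O(\sqrt n\log n)$ heavy solutions in all.

Next, label each light solution $x$ by a pair $(v,\alpha)\in S\times B$ that maximizes $w_v\lambda_v(x,\alpha)$. It suffices to show that each label is used $O(1)$ times. Lemma~\ref{lem:balls}(b) gives $\tau(x)\le sw_v\lambda_v(x,\alpha)+C$, while $\tau(x)>n^{1/10}\eta(x)\gg n^{1/10}$. Hence
\[
w_v\lambda_v(x,\alpha)\ge\frac{\tau(x)}{2s}\ge\tfrac12n^{1/20}\eta(x).
\]
If $x\ne y$ have the same label and $\eta(x)\le\eta(y)$, then \eqref{eq:triangle} and \eqref{eq:product} give
\[
\tfrac12n^{1/20}\eta(x)-\log2\le w_v\lambda_v(x,y)\le2\eta(y).
\]
By \eqref{eq:sizes}, it follows that
\begin{equation}\label{eq:gap}
\eta(y)\ge n^{1/30}\eta(x).
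\end{equation}

Solutions that are not large have $\tau_0/n\le\eta<n^{20}\tau_0$, so \eqref{eq:gap} allows $O(1)$ of them for each label. By Lemma~\ref{lem:heights}, a large solution with label $(v,\alpha)$ satisfies
\[
w_v\rho_v(x,\alpha)\ge\left(\frac{n-1}s-2\right)\eta(x)\ge n^{2/3}h(z(x))
\]
and $h(z(x))\ge n^{10}(3n\tau_0+1)$. By Lemma~\ref{lem:TS} and \eqref{eq:height}, the values of $\eta$ at two such solutions differ by a factor of at most $4n^{10}$. So \eqref{eq:gap} allows $O(1)$ of these as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $n$ is sufficiently large. If $n\ge s^{20}$, both claims follow from Lemma~\ref{lem:linear}. If $n<s^{20}$, then Lemmas~\ref{lem:scale} and~\ref{lem:large} give $|\cX|+3\ll\Phi\log n$, and the claim follows because $\log n\ll\log2s$.

It remains to treat bounded $n$. Three distinct roots $\alpha_1,\alpha_2,\alpha_3$ are defined over an extension $L/K$ of degree at most $n^3$. Let $S_L$ be the set of places of $L$ over $S$, and fix a solution $y$. For any solution $x$, written in coordinates with $x\in\cO_S^2$ and $F(x)\in\cO_S^\times$, the numbers $u_i=\det(x,\alpha_i)/\det(y,\alpha_i)$ are $S_L$-units, by the argument for \eqref{eq:integral}. The linear relation among the forms $\det(\cdot,\alpha_i)$ gives a fixed equation
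\[
a\,\frac{u_1}{u_3}+b\,\frac{u_2}{u_3}=1,\qquad a,b\in L^\times,
\]
and $u_1/u_3$ determines $x$. By Evertse \cite[Theorem 1]{Ev84}, such an equation has at most $3\cdot7^{[L:\QQ]+2|S_L|}\le3\cdot7^{4n^3s}$ solutions in $S_L$-units. For bounded $n$, this gives both claims once $C$ is large enough.
\end{proof}

\section{Remarks}\label{sec:remarks}

\subsection{Asymptotics}
For fixed $n$, Theorem~\ref{thm:main} gives
\[
\limsup_{s\to\infty}N(n,s)^{1/s}\le1+O\left(\frac{(\log n)^2}n\right),
\]
whereas the base in Evertse's bound is $5\cdot10^6n$. For $s=O(n/\log n)$, the number of solutions is polynomial in $n$. In all ranges, $N(n,s)\le C^sn$.

Taking $K=\QQ$, we find that Thue's equation $F(a,b)=m$ with $m\ne0$ has at most $C^{1+\omega(m)}n$ solutions in coprime integers. It has $O((1+\omega(m))n)$ such solutions once $n\ge(1+\omega(m))^{20}$.

\subsection{Review of other bounds}\label{sec:review}
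For Thue's equation, Stewart~\cite{Ste91} refined the Bombieri--Schmidt bound to $O_\varepsilon(n^{1+\omega(g)})$, where $g\ge|m|^{2/n+\varepsilon}$ is a divisor of $m$ coprime to the discriminant of $F$. This bound is at least quadratic in $n$ when $|m|>1$. Mosunov~\cite{Mos22} obtained absolute bounds for certain special equations of Thue and Thue--Mahler type.

\medskip

The case of three rational roots is the $S$-unit equation. There, Hirata-Kohno, Kawashima, Po\"els, and Washio~\cite{HKPW} improved Evertse's bound to $(3.1+5\cdot3.4^{[K:\QQ]})\,45^s$. We have not computed our constant $C$, and we claim no improvement for small $n$.

\medskip

The true dependence on $s$ remains open. Erd\H os, Stewart, and Tijdeman~\cite{EST88} constructed, for fixed $n$ and large $s$, equations with at least $\exp(s^{1/n-o(1)})$ solutions. So the second term in Theorem~\ref{thm:main} cannot be dropped.

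\medskip

Finally, let $A$ and $B$ be finite sets of positive integers with $|A|\ge|B|\ge3$, and let $\omega$ be the number of primes dividing $\prod_{a\in A,\,b\in B}(a+b)$. Gy\H ory, Stewart, and Tijdeman~\cite{GST86} proved that $\omega\gg\log|A|$. The solution of Erd\H os problem 126 (see~\cite{AB26}) improves this when $A=B$. Theorem~\ref{thm:main}, applied to $\prod_{b\in B}(X+bY)$ and its solutions $(a:1)$, improves it for sets of very different sizes:
\[
\omega\gg\frac{|B|}{(\log|B|)^2}\,\log|A|\qquad\text{whenever }|A|\ge|B|^{10}.
\]

\end{document}
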